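\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pp}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Helical braids and knotted solitons]{Helical braids and knotted solitons in the Landau--Lifshitz equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Landau--Lifshitz equation with easy-axis anisotropy in $\R^3$,
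$$m_t=m\times(\Delta m+m_3e_3),\qquad |m|=1 .$$
The topological solitons that have been computed for this equation are rings. In 2007 Sutcliffe asked whether a ferromagnet also has propagating solitons tied in a knot. We prove that it does. For every $p\ge2$ and all large $q$ we construct a smooth, exponentially localized solution that precesses and travels at constant speed, and is concentrated in a thin tube around the torus knot or link $T(p,q)$. We first use helical symmetry to build a straight braid of $p$ strings. We then show that the braid is nondegenerate for suitable pitches, and close it into a large ring.
\end{abstract}

\maketitle

\section{Introduction}

We consider the Landau--Lifshitz equation for a three-dimensional ferromagnet with easy axis $e_3=(0,0,1)$,
\be\label{LL}
m_t=m\times(\Delta m+m_3e_3),\qquad m:\R^3\times\R\to S^2 .
\ee
It is the Hamiltonian flow of the energy $\frac12\int(|\nabla m|^2+1-m_3^2)$. We are interested in {\em solitons}, namely solutions of the form
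\be\label{soliton}
m(x,t)=Q_{-\omega t}M(x-cte_3),\qquad M(x)\to e_3\ \text{ as }|x|\to\infty ,
\ee
where $Q_\phi$ is the rotation of angle $\phi$ about $e_3$. The set $M^{-1}(-e_3)$ is called the {\em core} of the soliton. If $-e_3$ is a regular value, the core is a link in $\R^3$. Its linking number with the preimage of another regular value is the {\em Hopf invariant} of $M$.

\medskip
Dzyaloshinskii and Ivanov \cite{DI} proposed in 1979 that \eqref{LL} has precessing solitons with nonzero Hopf invariant. Papanicolaou \cite{Pap} argued in 1993 that there should be magnetic vortex rings, which travel along their axis like the vortex rings of an ideal fluid. Such solutions were computed by Cooper \cite{Coo}, Sutcliffe \cite{Sut} and Borisov and Rybakov \cite{BR}. They are axially symmetric, and their core is a round circle.

\medskip
In the Skyrme--Faddeev model, which has the same fields, computations show solitons with a knotted core \cite{FN,BS}. Sutcliffe \cite[Section 4]{Sut} asked whether propagating knotted solitons exist in ferromagnets too. His search by constrained energy minimization found none: knotted initial data flattened, reconnected and became rings. Knots have since been computed in magnets with competing or chiral interactions \cite{Sut2,KK}. As far as we know, none has been found for \eqref{LL}, either numerically or rigorously.

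\medskip
The purpose of this paper is to construct such solutions. The building block is the planar soliton
\be\label{U}
U(y)=(\sin\theta(r)\cos\vp,\ \sin\theta(r)\sin\vp,\ \cos\theta(r)),\qquad y=re^{i\vp}\in\R^2=\mathbb C,
\ee
whose profile $\theta$ decreases from $\pi$ to $0$, see Section \ref{planar}. We put $\sigma=\frac12\int_{\R^2}|\nabla U|^2$. Given an integer $p\ge2$ and numbers $\nu,\rho>0$, we place a copy of $U$ on each of $p$ helices:
\be\label{Psi0}
\Psi_0(y,z)=e_3+\sum_{k=0}^{p-1}\big(U(y-\xi_k(z))-e_3\big),\qquad \xi_k(z)=\rho\, e^{i(\nu z+2\pi k/p)} .
\ee
This braid has period $\tau=2\pi/(p\nu)$ in $z$. We wrap $q$ periods around a circle by means of the positively oriented coordinates
\be\label{tor}
x=\Big((R+y_1)\cos\frac zR,\ -(R+y_1)\sin\frac zR,\ y_2\Big),\qquad 2\pi R=q\tau .
\ee
The helices $y=\xi_k(z)$ then form the torus link $T(p,q)$. It is a nontrivial knot when $p,q\geq 2$ are coprime.

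\begin{theorem}\label{teo1}
Let $0<\omega\le\frac13$, $p\ge2$ and $\ve>0$. There exist $\nu<\ve$, $\rho>1/\ve$ and $q_0$ such that, for every integer $q\ge q_0$, equation \eqref{LL} has a smooth solution \eqref{soliton} with $c>0$ and the following properties.
\begin{itemize}
\item[(i)] $M-e_3$ and all its derivatives decay exponentially.
\item[(ii)] The point $-e_3$ is a regular value of $M$, the core is the torus link $T(p,q)$, and the Hopf invariant is $(p-1)q$.
\item[(iii)] In the coordinates \eqref{tor} we have $|M-\Psi_0|<\ve$ everywhere. Moreover $|4\pi Rc-\sigma|<\ve$.
\end{itemize}
\end{theorem}

By (iii) the strands have a fixed thickness while their mutual distance is as large as we wish. The soliton is thus a thin tube tied in the given knot.

Theorem \ref{teo1} settles the existence part of Sutcliffe's question. It says nothing about stability, which he also had in mind, and we expect these knots to suffer from the pinching instability described in \cite{Sut}. The number $q_0$ is not explicit, so we do not obtain any prescribed knot such as the trefoil. The restriction $\omega\le\frac13$ is used only in the proof of Lemma \ref{spec}.

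\medskip
The main step is the following result on straight braids. We write $\bar f=(f_1,-f_2,f_3)$, and call a map $f(y,z)$ with values in $\R^3$ {\em symmetric} if, for all $\phi$,
\be\label{sym}
f(e^{i\phi}y,z+\phi/\nu)=Q_\phi f(y,z),\qquad f(y,z+\tau)=f(y,z),\qquad f(\bar y,-z)=\bar f(y,z).
\ee
The first identity is helical symmetry. The map $\Psi_0$ is symmetric.

\begin{theorem}\label{teo2}
Let $0<\omega\le\frac13$ and $p\ge2$. For every small $\nu>0$ there are a radius $\rho$, comparable to $|\log\nu|$, and a smooth symmetric map $\Psi:\R^3\to S^2$ such that $Q_{-\omega t}\Psi$ solves \eqref{LL}, $\Psi-e_3$ decays exponentially in $|y|$, and
$$\|\Psi-\Psi_0\|_{C^3(\R^3)}\le C\nu^2|\log\nu|^C .$$
Along a sequence $\nu\to0$ the solution is nondegenerate: the bounded $\tau$-periodic solutions of the linearized stationary equation are the linear combinations of $\pp_{y_1}\Psi$, $\pp_{y_2}\Psi$, $\pp_z\Psi$ and $e_3\times\Psi$.
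\end{theorem}

The construction starts from the idea used by D\'avila, del Pino, Musso and Wei \cite{DDMW} for helical vortex filaments in the Euler equations. One imposes a screw symmetry, puts copies of a planar profile at the vertices of a regular polygon, and removes the one remaining obstruction by tuning a scalar parameter. In \cite{DDMW} that parameter is the speed of rotation of the helices. Here the braid does not move. Its strings repel each other, and the radius $\rho$ is tuned so that the repulsion balances their tension. Helices balanced by their interaction were built for the Ginzburg--Landau equation in \cite{DDMR}.

To close the braid we must give up helical symmetry. The linearized operator then has two kinds of resonances, caused by oscillations of the thickness of the strings and of their relative phases. We avoid both by the choice of $\nu$. Gap conditions of this type go back to \cite{MM,DKW}. Once the braid is nondegenerate it can be bent, and the speed $c$ compensates for the curvature of the ring. Bending a periodic solution into a large closed one is a known device, see \cite{JP,AMPW,DMZ}.

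\medskip
Gustafson and Shatah \cite{GS} constructed the planar solitons and studied their stability under equivariant perturbations. For easy-plane anisotropy, travelling vortex rings, helices and waves of every subsonic speed were obtained in \cite{LW,WY,JLW}. Solitons with nonzero Hopf invariant have been found variationally in models with higher order terms \cite{LY,BM}. There one prescribes the Hopf invariant, which does not determine the knot type of the core. Braids of magnetic strings have been observed in chiral magnets \cite{Zh}, and closed braids serve in \cite{KK} as initial data for numerical minimization.

\section{The equation in a moving frame}

We set $\mu=\sqrt{1-\omega}$, and $V(n)=\frac12(1-n_3^2)-\omega(1-n_3)$ for $n\in S^2$. The map \eqref{soliton} solves \eqref{LL} if and only if
\be\label{TW}
-\Pi_M\big(\Delta M+(M_3-\omega)e_3\big)+c\,M\times\pp_{x_3}M=0 ,
\ee
where $\Pi_M$ is the orthogonal projection onto $M^\perp$.

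It is convenient to drop the constraint $|M|=1$. For maps $m$ with values in $\R^3\setminus\{0\}$ we consider the functional
$$\int\frac{|\nabla m|^2}{2|m|^2}+\mathcal V(m),\qquad \mathcal V(m)=V\Big(\frac m{|m|}\Big)+\frac{\mu^2}2\log^2|m| .$$
It is the sum of $\int\frac12|\nabla n|^2+V(n)$, where $n=m/|m|$, and $\frac12\int|\nabla\log|m||^2+\mu^2\log^2|m|$. Its $L^2$ gradient is
\be\label{S}
S[m]=-\frac{\Delta m}{|m|^2}+\sum_i\frac{2(m\cdot\pp_im)\,\pp_im-|\pp_im|^2m}{|m|^4}+\nabla\mathcal V(m).
\ee
If $|m|=1$, then $S[m]$ is the first term in \eqref{TW}. In general $m\cdot S[m]=(-\Delta+\mu^2)\log|m|$. By the maximum principle, a solution of
\be\label{main}
S[m]+c\,m\times\pp_{x_3}m=0\quad\text{in }\R^3,\qquad \tfrac12\le|m|\le2,
\ee
has $|m|=1$ and solves \eqref{TW}. It therefore suffices to solve \eqref{main}.

We denote by $L_m$ the linearization of $S$ at $m$. Being a Hessian, it is formally self-adjoint. If $|m|=1$ and $S[m]=0$, it acts as the Jacobi operator on fields tangent to the sphere, and as $-\Delta+\mu^2$ on the normal component. Near $e_3$ we have
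$$S[e_3+f]=(-\Delta+\mu^2)f+N[f],\qquad N[f]=O\big(|f|^2+|\nabla f|^2+|f||\nabla^2f|\big),$$
and we use this identity to define $N[f]$ whenever $e_3+f\neq0$.

We shall often use the following {\em decay principle}. Suppose that $f$ is bounded and
$$|(-\Delta+\mu^2)f|\le\delta(|f|+|\nabla f|)$$
outside a ball or a cylinder, with $\delta$ small in terms of $\mu$. Then $\Delta|f|^2\ge\mu^2|f|^2$ there, so $f$ decays exponentially by the maximum principle. For the equations considered below, the derivatives then decay as well, by local elliptic estimates.

In Sections \ref{planar}--\ref{nondeg} we have $c=0$ and $x=(y,z)\in\R^2\times\R$. We write $\la f,g\ra=\int_{\R^2}f\cdot g\,dy$, which may depend on $z$. The operators obtained by omitting all derivatives in $z$ are denoted by $S^y$, $N^y$, $L^y_m$. The operator $S$ preserves the symmetries \eqref{sym}. Differentiating the first of them we see that symmetric maps satisfy
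\be\label{screw}
\pp_zf=\nu\,(e_3\times f-\pp_\vp f).
\ee

\section{The planar soliton}\label{planar}

The map \eqref{U} solves $S[U]=0$ if
\be\label{ode}
\theta''+\frac{\theta'}r-\frac{\sin\theta\cos\theta}{r^2}=V'(\theta),\qquad V(\theta)=\tfrac12\sin^2\theta-\omega(1-\cos\theta).
\ee
For solutions with $\theta(0)=\pi$, the function $P=r^2\theta'^2-\sin^2\theta$ satisfies
\be\label{poh}
P'=2r^2\theta'\sin\theta\,(\cos\theta-\omega),\qquad P(r)=2r^2V(\theta(r))-4\int_0^rV(\theta(s))\,s\,ds .
\ee
The existence of a solution is known \cite{GS}. We give a short proof that yields the inequalities we need. Below, $K_0$ and $K_1$ are the modified Bessel functions.

\begin{lemma}\label{exist}
Equation \eqref{ode} has a decreasing solution with $\theta(r)=\pi-br+O(r^3)$ at the origin, $b>0$, and
\be\label{tail}
\sin\theta(r)=a_*K_1(\mu r)+O(e^{-3\mu r})\quad\text{as }r\to\infty,\qquad a_*>0 .
\ee
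This expansion can be differentiated. Moreover $\int_0^\infty V(\theta)\,r\,dr=0$, and $P>\max\{0,2r^2V(\theta)\}$ for $r>0$.
\end{lemma}

\begin{proof}
For $b>0$ let $\theta_b=\pi-br+O(r^3)$ be the solution of \eqref{ode}. Let $(0,r_b)$ be the largest interval on which $\theta_b>0$ and $P>0$. There $r\theta_b'<-\sin\theta_b$, and $P$ increases as long as $\cos\theta_b\le\omega$. If $r_b<\infty$, exactly one of $\theta_b$ and $P$ vanishes at $r_b$, and by \eqref{poh} it does so transversally. Hence the sets $\mathcal N=\{b:\theta_b(r_b)=0\}$ and $\mathcal P=\{b:P(r_b)=0\}$, in which $r_b<\infty$ is understood, are open and disjoint.

Small values of $b$ belong to $\mathcal N$. Indeed, let $r_1$ be the point where $V(\theta_b)$ first equals $-\omega$. Then $r_1\to\infty$ as $b\to0$, and \eqref{poh} gives $2\omega\le\theta_b'^2-2V(\theta_b)\le4\omega+o(1)$ at $r_1$. Any limit of $\theta_b(r_1+\cdot)$ solves $\theta''=V'(\theta)$ with $\theta'^2\ge2V(\theta)+2\omega$. It decreases to $0$ in finite time, with $\theta'^2\ge2\omega$ where $\cos\theta\ge\omega$.

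Large values of $b$ do not belong to $\mathcal N$. As $b\to\infty$, $\theta_b(r/b)$ converges locally uniformly to $\theta_\infty=\pi-2\arctan(r/2)$, and $\int_0^\infty V(\theta_\infty)\,r\,dr=+\infty$. Since $V(\theta)>0$ for small $\theta>0$, a large $b\in\mathcal N$ would have $\int_0^{r_b}V(\theta_b)\,r\,dr>0$. By \eqref{poh} this contradicts $P(r_b)>0$.

By connectedness there is a $b$ with $r_b=\infty$. Then $r\theta'<-\sin\theta$ forces $\theta\to0$, and $\theta$ decays exponentially by the decay principle. It solves the modified Bessel equation up to a term $O(\theta^3)$, which gives \eqref{tail}. Letting $r\to\infty$ in \eqref{poh} we get $\int_0^\infty V(\theta)r\,dr=0$. Since $V(\theta(r))$ is first negative and then positive, the integral in \eqref{poh} is negative for every $r>0$.
\end{proof}

We put
$$u=U-e_3,\qquad Z^1=\pp_1U,\qquad Z^2=\pp_2U,\qquad Z^3=e_3\times U .$$

\begin{lemma}\label{spec}
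The operator $L_U$ on $L^2(\R^2;\R^3)$ has essential spectrum $[\mu^2,\infty)$. Its kernel is spanned by $Z^1,Z^2,Z^3$. It has exactly one negative eigenvalue $-\lambda^2$, which is simple and has a normalized eigenfunction $Z^0$ tangent to the sphere.
\end{lemma}

\begin{proof}
The first claim holds because $U\to e_3$ exponentially. The operator is positive on normal fields, so we consider $f=\alpha e_\theta+\beta e_\vp$, where $e_\theta,e_\vp$ is the spherical frame at $U$. Let
$$\gamma=\cos\theta,\qquad g=-\frac{r\theta'}{\sin\theta},\qquad T=1-\frac{g^2-1}{r^2}.$$
Lemma \ref{exist} and equation \eqref{ode} give
\be\label{gT}
g>1,\qquad T<\frac{2\omega}{1+\gamma},\qquad r\gamma'=g\sin^2\theta,\qquad g'=r(\omega-T\gamma).
\ee
The second variation is $\int|\nabla f|^2-\big(|\nabla U|^2-(U_3-\omega)U_3\big)|f|^2-f_3^2$, that is,
$$\la L_Uf,f\ra=\int_{\R^2}\alpha\,\cA\alpha+\beta\,\cB\beta+\frac{\alpha_\vp^2+\beta_\vp^2+2\gamma(\alpha\beta_\vp-\beta\alpha_\vp)}{r^2}.$$
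Here
$$\cB=-\pp_r^2-\frac1r\pp_r+\frac{\gamma^2}{r^2}+\gamma^2-\omega\gamma-\theta'^2,\qquad \cA=\cB-T\sin^2\theta ,$$
and $\cA$ is the linearization of \eqref{ode}, up to sign. We decompose in Fourier modes in $\vp$. Maps vanishing near $0$ and near infinity are dense in $H^1(\R^2)$. So the lower bounds below, derived for such maps, extend to $H^1$ by Fatou's lemma.

\medskip\noindent{\em Mode $0$.} Since $\cB\sin\theta=0$ and $\sin\theta>0$, the operator $\cB$ is nonnegative and its kernel is spanned by $\sin\theta$. This gives $Z^3$. Using $\cB\sin\theta=0$ and \eqref{gT} we find, for any function $F$,
$$\cA\big(F(\gamma)\sin\theta\big)=\sin^3\theta\Big[\frac{g^2}{r^2}\big(4\gamma F'-(1-\gamma^2)F''\big)+(T\gamma-\omega)F'-TF\Big].$$
Where $\gamma<0$ we take $F=-\gamma$. The bracket equals $\omega-4\gamma g^2/r^2>0$. Where $\gamma>0$ we take $F=\sqrt\gamma$. There $g^2/r^2>1-T$ and $T<2\omega\le\frac23$, so $4\gamma^{3/2}$ times the bracket is at least
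$$1+7\gamma^2-T(1+9\gamma^2)-2\omega\gamma\ \ge\ \tfrac13(1-2\gamma+3\gamma^2)>0 .$$
Thus $\cA$ has a positive strict supersolution on each side of the point $r_0$ where $\gamma=0$. Consequently its quadratic form is positive on nonzero functions that vanish at $r_0$, and $\cA$ has at most one nonpositive eigenvalue. On the other hand $h=r\theta'$ satisfies $\cA h=-2V'(\theta)\not\equiv0$ and
$$\int_0^\infty h\,\cA h\,r\,dr=4\int_0^\infty V(\theta)\,r\,dr=0 .$$
Hence $\cA$ is not nonnegative. It has exactly one negative eigenvalue and no kernel.

\medskip\noindent{\em Modes $j\ge1$.} We follow the method of Li and Melcher \cite{LM}. On the fields $\alpha(r)\cos j\vp\,e_\theta+\beta(r)\sin j\vp\,e_\vp$ and $\alpha(r)\sin j\vp\,e_\theta-\beta(r)\cos j\vp\,e_\vp$, which decouple, the form is $\pi$ times
$$\cQ_j=\int_0^\infty\Big[\alpha\,\cA\alpha+\beta\,\cB\beta+\frac{j^2(\alpha^2+\beta^2)+4j\gamma\alpha\beta}{r^2}\Big]r\,dr .$$
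Translations give the null vector $(g\beta_0,\beta_0)$ of $\cQ_1$, where $\beta_0=r^{-1}\sin\theta$. Write $\alpha=g\beta_0f_1$, $\beta=\beta_0f_2$ and $d=f_1-f_2$, and let a dot denote the derivative in $t=\log r$. Then
\begin{align*}
\cQ_1&=\int\beta_0^2\big[g^2\dot f_1^2+\dot f_2^2-2\gamma g\,d^2\big]dt\\
&=\int\beta_0^2\big[(g^2-1)\dot f_1^2+(\dot f_1-d)^2+(\dot f_2+d)^2\big]dt .
\end{align*}
For the second equality we used $-2\gamma g\beta_0^2=\frac d{dt}\beta_0^2+2\beta_0^2$ and integrated by parts. So $\cQ_1\ge0$, with equality only when $f_1=f_2$ is constant. This gives $Z^1$ and $Z^2$. Finally, for $j\ge2$,
$$\cQ_j\ge\cQ_1+(j-1)^2\int_0^\infty(\alpha^2+\beta^2)\frac{dr}r .\qedhere$$
\end{proof}

The functions $u,Z^0,\dots,Z^3$ and their derivatives are $O(e^{-\mu r})$. The $Z^a$ are mutually orthogonal, and $\la Z^1,Z^1\ra=\la Z^2,Z^2\ra=\sigma$. We put $\iota=\la Z^3,Z^3\ra$. We also have
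\be\label{orth}
\la\pp_iZ^a,Z^b\ra=0\qquad\text{if }a,b\in\{1,2,3\}\text{ or }a=b=0 .
\ee
Indeed, the left side is antisymmetric in $(a,b)$. For $a,b\in\{1,2\}$ it vanishes because $U(-y)=Q_\pi U(y)$. For $a=3$ and $b\in\{1,2\}$ it is the integral of the Jacobian $\pp_iU_1\pp_bU_2-\pp_iU_2\pp_bU_1$, which is zero.

\medskip
The next lemma says that two distant solitons with equal phases repel. It is the analogue of the dipole interaction of baby Skyrmions \cite{PSZ}. Let
$$A=-\Delta_y+\mu^2,\qquad W(s)=2\pi a_*^2K_0(\mu s),\qquad \cW(y)=W(|y|),$$
and let $D(y)$ be the $3\times3$ block diagonal matrix ${\rm diag}(\nabla^2\cW(y),-\cW(y))$.

\begin{lemma}\label{inter}
For $i\in\{1,2\}$ and $a,b\in\{1,2,3\}$ we have, as $|\zeta-\zeta'|\to\infty$,
\begin{align*}
\la Au(\cdot-\zeta'),Z^i(\cdot-\zeta)\ra&=\pp_i\cW(\zeta-\zeta')+O(e^{-\frac32\mu|\zeta-\zeta'|}),\\
\la AZ^a(\cdot-\zeta'),Z^b(\cdot-\zeta)\ra&=D_{ab}(\zeta-\zeta')+O(e^{-\frac32\mu|\zeta-\zeta'|}).
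\end{align*}
\end{lemma}

\begin{proof}
Both formulas follow by differentiating
\be\label{I}
\la Au,Q_\phi u(\cdot-\zeta)\ra=-\cW(\zeta)\cos\phi+O(e^{-\frac32\mu|\zeta|}),
\ee
so we prove \eqref{I} together with its derivatives in $\zeta$ and $\phi$. The third components of $u$ and $Au$ are $O(e^{-2\mu r})$ and only contribute to the remainder. Let $w=U_1+iU_2$ and $\mathsf D=\pp_1+i\pp_2$. By \eqref{tail},
$$w=-\frac{a_*}\mu\,\mathsf DK_0(\mu|y|)+w_1,$$
where $w_1$ is integrable, and $w_1$ and $Aw$ are $O(e^{-3\mu r})$ at infinity. Since $AK_0(\mu|y|)=2\pi\delta_0$,
$$\int\overline{Aw}\;w(\cdot-\zeta)=\frac{2\pi a_*}\mu(\bar{\mathsf D}w)(-\zeta)+\int\bar w_1\,(Aw)(\cdot-\zeta).$$
Here $\bar{\mathsf D}w=-a_*\mu K_0(\mu|y|)+O(e^{-3\mu r})$, and the last integral is $O(e^{-2\mu|\zeta|})$. The same bounds hold for derivatives in $\zeta$. Multiplying by $e^{i\phi}$ and taking real parts we get \eqref{I}.
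\end{proof}

\section{The approximate solution}

In Sections 4--6, constants depend only on $\omega$ and $p$, and $O_*(\nu^a)$ stands for a quantity bounded by $C\nu^a|\log\nu|^C$.

Let $s_p=\sin(\pi/p)$. Each vertex of the polygon $\{\xi_k(z)\}$ has $n_p$ nearest neighbours, where $n_2=1$ and $n_p=2$ for $p\ge3$. They are at distance $\ell=2\rho s_p$ from it, and all other vertices are at distance at least $\sqrt2\,\ell$. We define $\ell_\nu$ by the balancing condition
\be\label{balance}
2n_ps_p^2\,|W'(\ell_\nu)|=\sigma\nu^2\ell_\nu ,
\ee
and we always assume that
\be\label{range}
|\ell-\ell_\nu|\le\nu^{1/2}.
\ee
Then $\ell\sim2\mu^{-1}|\log\nu|$ and $e^{-\mu\ell}=O_*(\nu^2)$.

We write $U_k$, $u_k$, $Z_k^a$ for $U$, $u$, $Z^a$ evaluated at $y-\xi_k(z)$, and we put $E_k=e^{-\mu|y-\xi_k(z)|}$. The functions $u_k$, $Z^a_k$ and their derivatives in $y$ are $O(E_k)$. Each derivative in $z$ gains a factor $O_*(\nu)$. For $k\ne l$ and $1\le s\le\infty$ we have
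\be\label{EE}
\|E_kE_l\|_{L^s(\R^2)}=O_*(\nu^2).
\ee

\begin{lemma}\label{error}
We have $\|S[\Psi_0]\|_{C^2(\R^3)}=O_*(\nu^2)$. At $z=0$,
\be\label{force}
\la S[\Psi_0],Z_0^1\ra=n_ps_p|W'(\ell)|-\sigma\nu^2\rho+O(\nu^{5/2}).
\ee
For $k\ne l$, $a,b\in\{1,2,3\}$ and all $z$,
\be\label{off}
\la L^y_{\Psi_0}Z_l^a,Z_k^b\ra=-D_{ab}(\xi_k-\xi_l)+O_*(\nu^3).
\ee
\end{lemma}

\begin{proof}
Since $S^y[U_k]=0$ and $L^y_{U_l}Z_l^a=0$, we have
$$S^y[\Psi_0]=N^y\Big[\sum_ju_j\Big]-\sum_jN^y[u_j],\qquad L^y_{\Psi_0}Z_l^a=\Big(DN^y\Big[\sum_ju_j\Big]-DN^y[u_l]\Big)Z_l^a .$$
At each point all the $u_j$ except one are small. Expanding around that one, we see that both expressions and their derivatives are $O(\sum_{i\ne j}E_iE_j)=O_*(\nu^2)$. By \eqref{S}, the difference $S[\Psi_0]-S^y[\Psi_0]$ and its derivatives are $O_*(\nu^2)$ too. This proves the first claim.

Fix $k$ and let $h=\sum_{j\ne k}u_j$. In the disc $|y-\xi_k|<\ell/2$,
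$$S^y[\Psi_0]=DN^y[u_k]h+O\Big(\sum_{j\ne k}E_j^2\Big),\qquad L^y_{\Psi_0}Z_l^a=DN^y[u_k]Z_l^a+O\Big(\sum_{j\ne k}E_j^2\Big).$$
The integral of $E_j^2E_k$ over this disc is $O_*(\nu^3)$. Outside the disc, the left sides and the terms containing $DN^y[u_k]$ are $O_*(\nu^2)$, while the integral of $E_k$ is $O_*(\nu)$. So when we pair with $Z_k^b$ we may keep only the terms containing $DN^y[u_k]$, at the cost of an error $O_*(\nu^3)$. Now $DN^y[u_k]=L^y_{U_k}-A$, and $L^y_{U_k}$ is self-adjoint. Hence
$$\la DN^y[u_k]f,Z_k^b\ra=-\la Af,Z_k^b\ra\qquad\text{for }f=h\text{ and }f=Z_l^a .$$
Lemma \ref{inter} then gives \eqref{off} and, at $z=0$,
$$\la S^y[\Psi_0],Z_0^1\ra=-\sum_{j\ne0}\pp_1\cW(\xi_0-\xi_j)+O_*(\nu^3)=n_ps_p|W'(\ell)|+O(\nu^{5/2}).$$
In the last step we used that the more distant vertices contribute $O_*(\nu^{2\sqrt2})$.

In the terms with derivatives in $z$ we may replace $\Psi_0$ by $U_0$, with an error $O_*(\nu^4)$, by \eqref{EE}. As $|U_0|=1$ and $U_0\cdot Z_0^1=0$, they contribute $-\la\pp_z^2U_0,Z_0^1\ra$. By \eqref{orth} this equals $\sigma\,{\rm Re}\,\xi_0''(0)=-\sigma\nu^2\rho$.
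\end{proof}

\section{Solving the helical problem}

Let $X^j$ be the space of symmetric maps with finite norm in $C^{j,1/2}(\R^3)$. The map
$$Z=-\pp_\rho\Psi_0=\sum_k\frac{\xi_k}\rho\cdot\nabla_yu_k$$
is symmetric.

\begin{prop}\label{lin}
For small $\nu$ and every $f\in X^1$ there is a unique pair $(v,d)\in X^3\times\R$ such that
$$L_{\Psi_0}v=f+dZ,\qquad \la v,Z_0^1\ra\big|_{z=0}=0 .$$
It satisfies $\|v\|_{X^3}+|d|\le C\|f\|_{X^1}$.
\end{prop}

\begin{proof}
The operator $L_{\Psi_0}$ differs from the isomorphism $|\Psi_0|^{-2}(-\Delta+\mu^2):X^3\to X^1$ by a first order operator whose coefficients decay as $|y|\to\infty$. The problem is therefore Fredholm of index zero, and it suffices to prove the estimate.

Suppose that it fails. Then there is a sequence with $\nu\to0$, $\|v\|_{X^3}+|d|=1$ and $\|f\|_{X^1}\to0$. Along a subsequence, $d\to d_\infty$ and $v(\xi_0(0)+y,z)\to v_\infty$ locally in $C^2$. By \eqref{screw} and $\nu\rho\to0$, the limit does not depend on $z$. It is bounded together with its derivatives, and
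$$L_Uv_\infty=d_\infty Z^1,\qquad v_\infty(\bar y)=\bar v_\infty(y),\qquad\la v_\infty,Z^1\ra=0 .$$
Pairing with $Z^1$ gives $d_\infty=0$. By the decay principle and Lemma \ref{spec}, $v_\infty$ is then a combination of $Z^1,Z^2,Z^3$. The reflection symmetry excludes $Z^2$ and $Z^3$, so $v_\infty=0$.

By \eqref{sym}, $v\to0$ uniformly within any fixed distance of the helices. By Schauder estimates, $\|v\|_{L^\infty}$ stays away from zero. So $|v|$ is bounded below at points whose distance to the helices tends to infinity. Translating to those points we obtain a bounded nonzero solution of $-\Delta v+\mu^2v=0$ in $\R^3$, which is impossible.
\end{proof}

The map $v\mapsto S[\Psi_0+v]$ is smooth from a small ball of $X^3$ to $X^1$, with bounds independent of $\nu$. Lemma \ref{error}, Proposition \ref{lin} and the contraction principle give $v$ and $d$, continuous in $\ell$, such that
\be\label{proj}
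S[\Psi_0+v]=dZ,\qquad\|v\|_{X^3}+|d|=O_*(\nu^2).
\ee

\begin{lemma}\label{small}
Let $m$ be $\Psi_0$ or $\Psi_0+v$, and let $f$ be one of $v$, $\pp_{y_1}v$, $\pp_{y_2}v$, $e_3\times v$. Then $\la L_mf,Z_k^a\ra=O_*(\nu^3)$ for $a=1,2,3$ and all $k$ and $z$.
\end{lemma}

\begin{proof}
We have $\|f\|_{C^2}=O_*(\nu^2)$, $\pp_zm=O_*(\nu)$ and $\pp_z^2m=O_*(\nu^2)$. Differentiating \eqref{screw} for $v$ we get $\pp_z^2f=O_*(\nu^3)(1+|y|)$. Therefore
$$L_mf=L^y_{U_k}f+O_*(\nu^3)(1+|y|)+O_*(\nu^2)\sum_{l\ne k}E_l .$$
We pair with $Z_k^a$, and use $L^y_{U_k}Z_k^a=0$ and \eqref{EE}.
\end{proof}

Now we pair \eqref{proj} with $Z_0^1$ at $z=0$. By \eqref{force}, \eqref{balance} and Lemma \ref{small},
$$(\sigma+o(1))\,d=\sigma\nu^2\rho\Big(\frac{|W'(\ell)|/\ell}{|W'(\ell_\nu)|/\ell_\nu}-1\Big)+O(\nu^{5/2}).$$
At $\ell=\ell_\nu\pm\nu^{1/2}$ the first term on the right is $\mp(\sigma\mu+o(1))\rho\,\nu^{5/2}$. It dominates the remainder, because $\rho\to\infty$. Hence $d=0$ for some $\ell$ in the range \eqref{range}. We fix this $\ell$ and set $\Psi=\Psi_0+v$. It solves \eqref{main} with $c=0$. So it takes values in $S^2$, and it is smooth by elliptic regularity.

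In the region $|y|\ge2\rho$ the map $\Psi-e_3$ is $O_*(\nu)$ in $C^2$, and the decay principle applies. It gives exponential decay at a rate independent of $\nu$. This proves the existence part of Theorem \ref{teo2}. It also shows that, as $\nu\to0$,
\be\label{tension}
\la\pp_{y_1}\Psi,\pp_{y_1}\Psi\ra=p\sigma+o(1),\qquad\la\pp_z\Psi,\pp_z\Psi\ra=o(1).
\ee

The map $U$ takes the value $-e_3$ only at the origin, where $\nabla(U_1,U_2)=b\,{\rm Id}$. Hence $\Psi(\cdot,z)$ takes this value at exactly $p$ points, which are close to the $\xi_k(z)$. At these points $\nabla_y(\Psi_1,\Psi_2)=b\,{\rm Id}+o(1)$. By \eqref{sym}, the core of $\Psi$ consists of the helices in \eqref{Psi0}, with $\rho$ replaced by $\rho+o(1)$. Since $U$ has degree $-1$, we also get
\be\label{degree}
\la\Psi\times\pp_{y_2}\Psi,\pp_{y_1}\Psi\ra=4\pi p .
\ee

\section{The linearized problem without helical symmetry}\label{nondeg}

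In this section we complete the proof of Theorem \ref{teo2}. Let
$$\kappa_\nu=\frac{2n_pW(\ell_\nu)}{\iota\nu^2}=\frac{\sigma\ell_\nu}{\iota\mu s_p^2}\,\frac{K_0(\mu\ell_\nu)}{K_1(\mu\ell_\nu)} .$$
We impose the gap conditions
\be\label{gap}
\frac\lambda\nu\in\Z+\frac12,\qquad\Big|\kappa_\nu-\frac{n^2}{\sin^2(n\pi/p)}\Big|\ge1\quad\text{for all }n\in\Z\setminus p\Z .
\ee
They hold along a sequence $\nu\to0$. Indeed, for $\nu_j=\lambda/(j+\frac12)$ we have $\kappa_{\nu_j}\to\infty$ and $\kappa_{\nu_{j+1}}-\kappa_{\nu_j}\to0$. The set of numbers $n^2/\sin^2(n\pi/p)$ has at most $\sqrt K$ points in $[0,K]$, so it has gaps of length at least $3$ arbitrarily far out.

\begin{prop}\label{nd}
If $\nu$ is small and satisfies \eqref{gap}, the bounded $\tau$-periodic solutions of $L_\Psi f=0$ form a space of dimension at most four.
\end{prop}

\begin{proof}
We write $L=L_\Psi$ and $\cQ(f,g)=\int_0^\tau\la Lf,g\ra\,dz$. This is a symmetric form on $H^1(\R^2\times\R/\tau\Z)$. By the decay principle, the solutions in question belong to this space. From \eqref{S} and $|\Psi|=1$,
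\be\label{L}
L=-\pp_z^2+J\pp_z+L^y_\Psi+O_*(\nu^2),\qquad Jf=2(\Psi\cdot f)\pp_z\Psi-2(\pp_z\Psi\cdot f)\Psi ,
\ee
where the remainder is multiplication by a matrix, and $J=O_*(\nu)$. Consequently, for $a=0,\dots,3$,
\be\label{LZ}
LZ_k^a=-\delta_{a0}\lambda^2Z_k^0+O_*(\nu^2)E_k+O\Big(\sum_{l\ne k}E_kE_l\Big).
\ee
For a scalar function $\eta(z)$ we have
\be\label{comm}
L(\eta Z_k^a)=\eta\,LZ_k^a-\eta''Z_k^a+\eta'(JZ_k^a-2\pp_zZ_k^a).
\ee

\medskip\noindent{\em Step 1. Decomposition.} Given $p\tau$-periodic functions $\eta=(\eta^1,\eta^2,\eta^3)$ and $\eta^0$, we put $\eta_k^a(z)=\eta^a(z+k\tau)$ and
$$\cZ\eta=\sum_k\sum_{a=1}^3\eta_k^aZ_k^a,\qquad\cZ^0\eta^0=\sum_k\eta_k^0Z_k^0 .$$
These maps are $\tau$-periodic, because $\xi_k(z)=\xi_0(z+k\tau)$. We use the norms
$$\|\eta\|_\nu^2=\int_0^{p\tau}|\eta'|^2+\nu^2|\eta|^2,\qquad\|\eta^0\|_1^2=\int_0^{p\tau}|(\eta^0)'|^2+|\eta^0|^2 .$$
By \eqref{EE}, the Gram matrix of the $Z_k^a$ is almost diagonal. So a solution $f$ can be written uniquely as
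$$f=\cZ\eta+\cZ^0\eta^0+w,\qquad\la w,Z_k^a\ra=0\quad\text{for all }z,\ k\text{ and }a=0,\dots,3 .$$

\medskip\noindent{\em Step 2. The remainder $w$.} For fixed $z$ take a partition of unity $\chi_\infty^2+\sum_k\chi_k^2=1$ with gradients $O(1/\ell)$, such that $\chi_k=1$ for $|y-\xi_k|<\ell/4$ and $\chi_k=0$ for $|y-\xi_k|>\ell/2$. Up to an error $o(1)\|w\|_{L^2}^2$, the number $\la L^y_\Psi w,w\ra$ is the sum of the same expressions for $\chi_\infty w$ and the $\chi_kw$. The coefficients of $L_\Psi^y$ are within $o(1)$ of those of $A$ on the support of $\chi_\infty$, and of those of $L^y_{U_k}$ on the support of $\chi_k$. Also $\la\chi_kw,Z_k^a\ra=o(1)\|w\|_{L^2}$. Lemma \ref{spec} thus gives $\la L^y_\Psi w,w\ra\ge C^{-1}\|w\|^2_{H^1(\R^2)}$. By \eqref{L},
$$\cQ(w,w)\ge C^{-1}\|w\|^2,$$
where $\|w\|$ is the $L^2$ norm over one period.

When \eqref{comm} is paired with $w$, the multiples of $Z_k^a$ drop out. So by \eqref{LZ} and \eqref{EE}, for all $\tilde\eta$ and $\tilde\eta^0$,
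\be\label{cross}
|\cQ(\cZ\tilde\eta+\cZ^0\tilde\eta^0,w)|\le O_*(\nu)\big(\|\tilde\eta\|_\nu+\|\tilde\eta^0\|_1\big)\|w\| .
\ee
Since $\cQ(f,w)=0$, we obtain
\be\label{w}
\|w\|\le O_*(\nu)\big(\|\eta\|_\nu+\|\eta^0\|_1\big).
\ee

\medskip\noindent{\em Step 3. The thickness $\eta^0$.} We pair \eqref{comm} with $\tilde\eta_l^bZ_l^b$, sum, and integrate by parts. Each of the forms $\cQ(\cZ\eta,\cZ\tilde\eta)$, $\cQ(\cZ\eta,\cZ^0\tilde\eta^0)$ and $\cQ(\cZ^0\eta^0,\cZ^0\tilde\eta^0)$ becomes a sum of terms
\be\label{terms}
\int_0^\tau\eta_k^a\tilde\eta_l^b\la LZ_k^a,Z_l^b\ra+(\eta_k^a)'(\tilde\eta_l^b)'\la Z_k^a,Z_l^b\ra+(\eta_k^a)'\tilde\eta_l^b\,\Gamma_{kl}^{ab},
\ee
where
$$\Gamma_{kl}^{ab}=\pp_z\la Z_k^a,Z_l^b\ra+\la JZ_k^a-2\pp_zZ_k^a,Z_l^b\ra=O_*(\nu).$$
In fact $\Gamma_{kl}^{ab}=O_*(\nu^3)$, unless $k=l$ and exactly one of $a,b$ is zero. For $k\ne l$ this follows from \eqref{EE}. For $k=l$ it follows from \eqref{orth} and from $\Psi\cdot Z_k^a=(\Psi-U_k)\cdot Z_k^a=O_*(\nu^2)$. Together with \eqref{LZ} this gives
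\begin{gather}
\cQ(\cZ^0\eta^0,\cZ^0\tilde\eta^0)=\int_0^{p\tau}\big[(\eta^0)'(\tilde\eta^0)'-\lambda^2\eta^0\tilde\eta^0\big]+O_*(\nu^2)\|\eta^0\|_1\|\tilde\eta^0\|_1,\label{Q00}\\
|\cQ(\cZ\eta,\cZ^0\tilde\eta^0)|\le O_*(\nu)\|\eta\|_\nu\|\tilde\eta^0\|_1 .\label{Q0}
\end{gather}
The Fourier frequencies of $\eta^0$ are $n\nu$, $n\in\Z$. By the first condition in \eqref{gap},
$$|n^2\nu^2-\lambda^2|\ge C^{-1}\nu\,(1+n^2\nu^2).$$
Let $\tilde\eta^0$ be obtained from $\eta^0$ by changing the sign of the modes with $|n|\nu<\lambda$. Then $\cQ(f,\cZ^0\tilde\eta^0)=0$, combined with \eqref{cross}, \eqref{w}, \eqref{Q00} and \eqref{Q0}, yields
$$\nu\|\eta^0\|_1\le O_*(\nu^2)\|\eta^0\|_1+O_*(\nu)\|\eta\|_\nu .$$
Therefore
\be\label{slave}
\|\eta^0\|_1\le O_*(1)\|\eta\|_\nu,\qquad\|w\|\le O_*(\nu)\|\eta\|_\nu .
\ee
Now $\cQ(f,\cZ\tilde\eta)=0$, together with \eqref{cross} and \eqref{Q0}, shows that
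\be\label{red}
|\cQ(\cZ\eta,\cZ\tilde\eta)|\le O_*(\nu)\|\eta\|_\nu\|\tilde\eta\|_\nu\qquad\text{for all }\tilde\eta .
\ee

\medskip\noindent{\em Step 4. The form governing positions and phases.} Let $a,b\in\{1,2,3\}$. Since $(L-L^y_{\Psi_0})Z_k^a=O_*(\nu^2)E_k$, formula \eqref{off} gives
$$\la LZ_k^a,Z_l^b\ra=-D_{ab}(\xi_k-\xi_l)+O_*(\nu^3),\qquad k\ne l .$$
The diagonal terms are determined by the invariances of the equation. Let $Y^1=\pp_{y_1}$, $Y^2=\pp_{y_2}$ and $Y^3=e_3\times{}$. Then $LY^a\Psi=0$ and $\sum_kZ_k^a=Y^a\Psi-Y^av$. By Lemma \ref{small},
$$\sum_k\la LZ_k^a,Z_l^b\ra=O_*(\nu^3).$$
Hence the first terms in \eqref{terms} add up to
$$\int_0^\tau\sum_{k<l}D(\xi_k-\xi_l)(\eta_k-\eta_l)\cdot(\tilde\eta_k-\tilde\eta_l)+O_*(\nu)\|\eta\|_\nu\|\tilde\eta\|_\nu .$$
We keep only nearest neighbours and replace $\ell$ by $\ell_\nu$. This changes $D$ by $O_*(\nu^{5/2})$.

Write $\eta=(\zeta,\phi)$, with $\zeta=\eta^1+i\eta^2$ and $\phi=\eta^3$. Let $\delta h=h(\cdot+\tau)-h$ for any function $h$, and let $e=\delta\xi_0/\ell$. Along the unit vector $e$ we have $\nabla^2\cW=(W'/\ell)\,{\rm Id}+(W''-W'/\ell)\,e\otimes e$. Using \eqref{balance} we obtain
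\be\label{QF}
\cQ(\cZ\eta,\cZ\tilde\eta)=\sigma\cF_1(\zeta,\tilde\zeta)+\iota\cF_2(\phi,\tilde\phi)+O_*(\nu^{1/2})\|\eta\|_\nu\|\tilde\eta\|_\nu ,
\ee
where $\cF_1$ and $\cF_2$ are the symmetric bilinear forms with
\begin{align*}
\cF_1(\zeta,\zeta)&=\int_0^{p\tau}|\zeta'|^2-\frac{\nu^2}{4s_p^2}|\delta\zeta|^2+\Upsilon\nu^2(e\cdot\delta\zeta)^2,\\
\cF_2(\phi,\phi)&=\int_0^{p\tau}\phi'^2-\frac{\kappa_\nu\nu^2}4(\delta\phi)^2 .
\end{align*}
The number $\Upsilon=\frac{n_p}{2\sigma\nu^2}\big(W''(\ell_\nu)-W'(\ell_\nu)/\ell_\nu\big)$ is comparable to $\ell_\nu$. In particular $\Upsilon\ge1$.

\medskip\noindent{\em Step 5. Conclusion.} On the mode $e^{in\nu z}$, the first two terms of $\cF_1$ have symbol
$$\nu^2\Big(n^2-\frac{\sin^2(n\pi/p)}{s_p^2}\Big).$$
It vanishes for $n=0,\pm1$ and is positive otherwise. So $\cF_1\ge0$, and its null vectors are the functions $\zeta=c_0+c_1e^{i\nu z}+c_{-1}e^{-i\nu z}$ with $e\cdot\delta\zeta=0$. The last condition means ${\rm Re}\,c_1=0$ and $c_{-1}=0$. The null space $\mathcal K$ of $\cF_1$ therefore has real dimension three. In the variable $\nu z$, the form $\nu^{-1}\cF_1$ with $\Upsilon$ replaced by $1$ does not depend on $\nu$, and it is a compact perturbation of the $H^1$ norm. It follows that
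$$\cF_1(\zeta,\zeta)\ge C^{-1}\|\zeta\|_\nu^2\qquad\text{if $\zeta$ is orthogonal to $\mathcal K$ in $L^2$.}$$

The symbol of $\cF_2$ is $\nu^2(n^2-\kappa_\nu\sin^2(n\pi/p))$. By the second condition in \eqref{gap}, its absolute value is at least $\nu^2n^2/(1+\kappa_\nu)$. Note that $\kappa_\nu=O(|\log\nu|)$.

Assume now that $\zeta$ is orthogonal to $\mathcal K$ and that $\phi$ has mean zero. These are four linear conditions on $f$. Take $\tilde\zeta=\zeta$, and let $\tilde\phi$ be obtained from $\phi$ by changing the sign of the modes on which the symbol of $\cF_2$ is negative. Then \eqref{red} and \eqref{QF} give
$$|\log\nu|^{-1}\|\eta\|_\nu^2\le O_*(\nu^{1/2})\|\eta\|_\nu^2 .$$
Thus $\eta=0$, and $f=0$ by \eqref{slave}.
\end{proof}

The four maps listed in Theorem \ref{teo2} are bounded periodic solutions of $L_\Psi f=0$. They are linearly independent. Indeed, a relation $(\mathbf a\cdot\nabla)\Psi+a_0\,e_3\times\Psi=0$ makes the core of $\Psi$ invariant under translations in the direction $\mathbf a$. As the core consists of helices, $\mathbf a=0$, and then $a_0=0$. With Proposition \ref{nd}, this proves Theorem \ref{teo2}. \qed

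\section{Proof of Theorem \ref{teo1}}

We fix a small $\nu$ satisfying \eqref{gap}. From now on constants may depend on $\nu$, and $q\to\infty$. The map $\pp_{y_1}\Psi$ has the last symmetry in \eqref{sym}, while $\pp_{y_2}\Psi$, $\pp_z\Psi$ and $e_3\times\Psi$ have it with the opposite sign. Theorem \ref{teo2} therefore shows that
\be\label{ker}
\begin{gathered}
\text{every bounded $\tau$-periodic solution of $L_\Psi f=0$}\\
\text{with $f(\bar y,-z)=\bar f(y,z)$ is a multiple of $\pp_{y_1}\Psi$.}
\end{gathered}
\ee

Let $X_q^j$ be the space of maps with finite norm in $C^{j,1/2}(\R^3)$ such that
$$f(Q_{2\pi/q}x)=f(x),\qquad f(x_1,-x_2,-x_3)=\bar f(x).$$
Both terms in \eqref{main} preserve these symmetries. In the coordinates \eqref{tor} they are the last two symmetries in \eqref{sym}, and
\be\label{lap}
\Delta_x=\Delta_y+\frac1{R+y_1}\pp_{y_1}+\frac{R^2}{(R+y_1)^2}\pp_z^2,\qquad\pp_{x_3}=\pp_{y_2}.
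\ee
Let $\chi$ be a smooth function with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. We define
$$\Psi_R=e_3+\chi(4|y|/R)\,(\Psi-e_3)\ \in X_q^2 .$$
By \eqref{lap} and the exponential decay of $\Psi-e_3$, we have $\|S[\Psi_R]\|_{X^0_q}\le C/R$. Moreover, locally uniformly in $(y,z)$,
\be\label{limerr}
R\,S[\Psi_R]\to-\Pi_\Psi\big(\pp_{y_1}\Psi-2y_1\pp_z^2\Psi\big).
\ee

\begin{prop}\label{bend}
For large $q$ and every $f\in X_q^0$ there is a unique pair $(v,c)\in X_q^2\times\R$ such that
$$L_{\Psi_R}v+c\,\Psi_R\times\pp_{x_3}\Psi_R=f,\qquad\int_0^\tau\!\!\int_{|y|<R/4}v\cdot\pp_{y_1}\Psi\,dy\,dz=0 .$$
It satisfies $\|v\|_{X_q^2}+|c|\le C\|f\|_{X_q^0}$, with $C$ independent of $q$.
\end{prop}

\begin{proof}
The operator $L_{\Psi_R}-|\Psi_R|^{-2}(-\Delta+\mu^2)$ is of first order and has compactly supported coefficients. So the problem is Fredholm of index zero, and it suffices to prove the estimate.

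Suppose that $q\to\infty$, $\|v\|_{X_q^2}+|c|=1$ and $\|f\|_{X_q^0}\to0$. Along a subsequence, $c\to c_\infty$, and $v\to v_\infty$ locally in $C^2$ in the variables $(y,z)$. The limit is bounded together with its derivatives, has the last two symmetries in \eqref{sym}, and solves
$$L_\Psi v_\infty+c_\infty\Psi\times\pp_{y_2}\Psi=0 .$$
We pair with $\pp_{y_1}\Psi$ and integrate over a period. By \eqref{degree} we get $c_\infty=0$. Then \eqref{ker} and the orthogonality condition give $v_\infty=0$.

Thus $v\to0$ uniformly within any fixed distance of the circle $y=0$. By Schauder estimates, $|v|$ is bounded below at points whose distance to this circle tends to infinity. Translating to those points in Cartesian coordinates, we obtain a bounded nonzero solution of $-\Delta v+\mu^2v=0$ in $\R^3$. This is a contradiction.
\end{proof}

For $M=\Psi_R+v$, equation \eqref{main} reads
$$L_{\Psi_R}v+c\,\Psi_R\times\pp_{x_3}\Psi_R=-S[\Psi_R]+\mathcal R(v,c).$$
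The remainder $\mathcal R:X^2_q\times\R\to X_q^0$ is smooth near the origin and vanishes to second order there, with bounds independent of $q$. For all large $q$, Proposition \ref{bend} and the contraction principle give a solution with
\be\label{final}
\|v\|_{X_q^2}+|c|\le C/R .
\ee
Then $|M|=1$, the map $M$ is smooth, and \eqref{soliton} solves \eqref{LL}. Outside a ball we have $M-e_3=v$, and the decay principle applies because of \eqref{final}. This proves (i).

\medskip
Next we compute the speed. By \eqref{final} and \eqref{limerr}, any subsequential limit $(v_1,c_1)$ of $(Rv,Rc)$ is bounded and periodic, and satisfies
$$L_\Psi v_1+c_1\Psi\times\pp_{y_2}\Psi=\Pi_\Psi\big(\pp_{y_1}\Psi-2y_1\pp_z^2\Psi\big).$$
We pair with $\pp_{y_1}\Psi$, use \eqref{degree}, and integrate by parts in $z$ and in $y_1$. The result is
$$4\pi p\tau\,c_1=\int_0^\tau\!\!\int_{\R^2}|\pp_{y_1}\Psi|^2-|\pp_z\Psi|^2\,dy\,dz .$$
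By \eqref{tension}, $4\pi c_1$ is as close to $\sigma$ as we wish if $\nu$ was fixed small enough. In particular $c>0$ for large $q$. Together with \eqref{final} and the bound for $\Psi-\Psi_0$, this proves (iii).

\medskip
It remains to identify the topology. By \eqref{final} and the description of the core of $\Psi$, the point $-e_3$ is a regular value of $M$. In the coordinates \eqref{tor}, the core of $M$ consists of $p$ graphs over $z$, which are within $O(1/R)$ of the helices that form the core of $\Psi$. Over $0\le z\le q\tau$ these helices turn by the angle $2\pi q/p$. So the core is the closure of the braid made of $q$ consecutive $1/p$ turns of $p$ strands. This is the torus link $T(p,q)$.

Along the core, $\nabla_y(M_1,M_2)$ is close to $b\,{\rm Id}$. All strands therefore inherit the same orientation. For small $s>0$, the preimage of $(s,0,-\sqrt{1-s^2})$ is isotopic, in the complement of the core, to a small translate of the core in the direction $y_1$. The linking number of a closed braid with such a translate is the algebraic number of crossings of the braid. Each $1/p$ turn has $p-1$ positive crossings, so the Hopf invariant is $(p-1)q$. This proves (ii) and completes the proof of Theorem \ref{teo1}. \qed

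\end{document}
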